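\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\def\eps{\varepsilon} \def\d{\,\mathrm{d}}
\def\bA{\mathbb A} \def\bC{\mathbb C} \def\bK{\mathbb K} \def\bL{\mathbb L}
\def\bN{\mathbb N} \def\bP{\mathbb P} \def\bQ{\mathbb Q} \def\bR{\mathbb R}
\def\bT{\mathbb T} \def\bZ{\mathbb Z}
\def\bb{\mathbf b} \def\bh{\mathbf h} \def\bi{\mathbf i} \def\bu{\mathbf u}
\def\bx{\mathbf x} \def\by{\mathbf y} \def\bz{\mathbf z}
\def\balp{\boldsymbol\alpha} \def\bbet{\boldsymbol\beta}
\def\cA{\mathcal A} \def\cC{\mathcal C} \def\cE{\mathcal E} \def\cG{\mathcal G}
\def\cO{\mathcal O} \def\cX{\mathcal X} \def\cY{\mathcal Y}
\def\fh{\mathfrak h} \def\fM{\mathfrak M} \def\fS{\mathfrak S}

\begin{document}
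\title[Polynomials on a hypersurface]{Equidistribution of polynomials of every degree on a hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a rational cubic form whose $h$-invariant exceeds $208$, and let $G$ be a real polynomial. We prove that the values of $G$ at the integer zeros of $F$ are equidistributed modulo one, unless $G$ is congruent modulo $F$ to a rational polynomial plus a constant. The degree of $G$ is unrestricted, and may be far larger than the number of variables. This follows from an analogue of Weyl's inequality, with a power saving, which we establish for forms $F$ of any degree whose singular locus has large codimension in terms of $\deg F$ alone. Under the same hypothesis we extend the Green--Tao theorem on polynomial orbits in nilmanifolds to the integer zeros of $F$. The method is to cover these zeros evenly by rational curves.
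\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Sargent \cite{Sar} showed, by means of unipotent dynamics, that suitable real linear forms take equidistributed values at the integer points of a rational quadric. A hypersurface of higher degree usually carries no unipotent flow, but Chow \cite{Chow} was able to treat cubic hypersurfaces by the circle method. One of his theorems asserts that irrational linear forms are equidistributed modulo one on the integer zeros of a cubic form $F$ as soon as $h(F)>16$. Here the \emph{$h$-invariant} $h(F)$ is the least codimension of a rational linear space on which $F$ vanishes.

That theorem is the counterpart of the linear case of Weyl's theorem \cite{Weyl}. In this paper we prove the counterpart of the whole of Weyl's theorem. The main point is that the hypersurface is fixed while the degree of the polynomial is arbitrary. For a form $F$ in $n$ variables, write
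\[
Z=\{\bx\in\bZ^n:F(\bx)=0\},\qquad Z(P)=\{\bx\in Z:|\bx|\le P\}.
\]

\begin{thm}\label{thm1}
Let $F$ be a rational cubic form with $h(F)>208$, and let $G_1,\ldots,G_r\in\bR[\bx]$ have any degrees. The vectors $(G_1(\bx),\ldots,G_r(\bx))$, for $\bx\in Z(P)$, become equidistributed modulo one as $P\to\infty$ if and only if no nontrivial integer combination of $G_1,\ldots,G_r$ lies in
\begin{equation}\label{obstruction}
\bR+\bQ[\bx]+F\cdot\bR[\bx].
\end{equation}
\end{thm}

We deduce this from a quantitative estimate, valid for a form $F\in\bZ[\bx]$ of any degree $d\ge2$. Let $\sigma$ be the affine dimension of the singular locus $\{\nabla F=0\}$. Put
\[
\fh=\begin{cases}\max(h(F),n-\sigma),&d=3\\ n-\sigma,&d\ne3,\end{cases}
\qquad
k=\begin{cases}2,&d=3\\ d!,&d\ne3.\end{cases}
\]
Our hypothesis throughout is that
\begin{equation}\label{numvars}
\fh>2^d(d-1)(2dk+1).
\end{equation}
When $d=3$ the right hand side is $208$.

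Call a polynomial \emph{reduced} if none of its monomials is divisible by the lexicographically leading monomial of $F$. Each $G\in\bR[\bx]$ is congruent modulo $F$ to a unique reduced polynomial $\sum_Ig_I\bx^I$, whose degree is no larger. Define
\[
H_P(G)=\min_{q\in\bN}\ \max\Bigl(q,\ \max_{I\ne0}P^{|I|}\|qg_I\|\Bigr).
\]
This measures how far $G$ is from the major arcs, modulo $F$.

\begin{thm}\label{thm2}
Assume \eqref{numvars}, and let $D\in\bN$. There exists $c=c(F,D)>0$ such that
\[
\sum_{\bx\in Z(P)}e(G(\bx))\ll_{F,D}P^{n-d}H_P(G)^{-c}
\]
for all $P\ge1$ and all $G\in\bR[\bx]$ of degree at most $D$.
\end{thm}

The trivial bound is $O(P^{n-d})$, so this has the same shape as Weyl's inequality for a sum over a box. For example, if some $g_I$ with $I\ne0$ is an algebraic irrational, then we save a power of $P$. We also obtain a version of Vinogradov's mean value theorem on $Z$, although $Z$ has no translation invariance. Let $\Delta$ be the sum of the degrees of the reduced monomials of degree at most $D$. The coefficient vectors modulo one with $H_P(G)\le Q$ have measure $O(Q^{O(1)}P^{-\Delta})$. Hence, for large $s$, the system
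\[
\bx_1^I+\ldots+\bx_s^I=\by_1^I+\ldots+\by_s^I\qquad(1\le|I|\le D)
\]
has $O(P^{2s(n-d)-\Delta})$ solutions with all $\bx_i,\by_i\in Z(P)$, which is the expected order of magnitude.

Weyl's theorem was extended to nilmanifolds by Leibman \cite{Lei}, and this was made quantitative by Green and Tao \cite{GT}. Our third result carries their theorem over to $Z$. As in \cite{GT}, fix a nontrivial connected and simply connected nilpotent Lie group $\cG$, a lattice $\Lambda$, a rational filtration $\cG_\bullet$ of degree $D$, and a Mal'cev basis. A \emph{horizontal character} is a continuous homomorphism $\chi:\cG\to\bR$ with $\chi(\Lambda)\subseteq\bZ$. It is described by an integer vector, whose norm we denote by $|\chi|$.

\begin{thm}\label{thm3}
Assume \eqref{numvars}. Let $g:\bZ^n\to\cG$ be a polynomial map adapted to $\cG_\bullet$, and let $\varphi:\cG/\Lambda\to\bC$ have mean zero and Lipschitz norm at most one. Then
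\[
\sum_{\bx\in Z(P)}\varphi(g(\bx)\Lambda)\ll P^{n-d}\Bigl(\min_{\chi\ne0}\bigl(|\chi|+H_P(\chi\circ g)\bigr)\Bigr)^{-c}.
\]
Here $c>0$ and the implied constant depend only on $F$ and the nilmanifold data.
\end{thm}

In particular, if $F$ has a nonsingular zero over every completion of $\bQ$, then $g(\bx)\Lambda$ is equidistributed along $Z$ if and only if no $\chi\circ g$ with $\chi\ne0$ lies in \eqref{obstruction}.

Let us compare these statements with earlier work. For linear forms, Chow's hypothesis $h>16$ is weaker than ours. His argument detects the equation $F=0$ by integrating the sum of $e(\alpha F(\bx)+G(\bx))$ over $\alpha$, so it must save a factor $P^d$ in this sum. Weyl differencing removes $G$ if $D<d$. If $D>d$ then it saves at most $P^{n/2^{D-1}}$, and the number of variables has to grow exponentially with $D$, as it does in the work of Browning and Heath-Brown \cite{BHB} on forms of differing degrees. For spheres modulo a prime, Sun \cite{Sun} proved an equidistribution theorem for $s$-step nilsequences in dimension at least $s+13$. Magyar and Sun \cite{MS} treat real spheres, and point out the need for estimates over integer points. We know of no earlier result which handles polynomials of all degrees on the integer points of a fixed nonsingular hypersurface of degree three or more.

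Our approach is to keep $G$ out of the circle method altogether. We use the circle method only to count polynomial curves $\gamma(t)$ of degree $k$ lying on the hypersurface, and we show that these cover almost all of $Z(P)$ with a predictable multiplicity. The curves then play the part of unipotent orbits. On each of them $G$ becomes a polynomial in one variable, for which a tiny saving is enough. Lines would not do, since a real cubic hypersurface can have a strictly convex component.

In \S\ref{Weyl} we record the estimates that we need from the method of Birch \cite{Bir}. Boxes of unequal sizes are handled as by Schindler \cite{Sch} and by Brandes \cite{Bra}, who counts lines through rational points. In \S\ref{local} we construct curves through local points, using Koll\'ar's technique \cite{Kol99} of smoothing a comb with conjugate teeth. We count the curves through a typical integer point in \S\ref{variance}. This leads in \S\ref{transference} to a transference principle: any bounded function that is biased on $Z(P)$ is biased on many curves. The leading coefficient of a curve is a smaller point of $Z$, and in \S\ref{descent} we iterate this observation to approximate the coefficients of $G$ by rationals. Theorems \ref{thm1} and \ref{thm2} are completed in \S\ref{pruning}, and Theorem \ref{thm3} in \S\ref{nil}.

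We write $e(x)=e^{2\pi ix}$ and $\bT=\bR/\bZ$. For a vector, $|\cdot|$ is the maximum norm and $\|\cdot\|$ is the distance to the nearest integer vector. The letter $v$ denotes a place of $\bQ$. We put $e_\infty=e$, and $e_p$ is $e$ composed with the $p$-adic fractional part. The letters $c$ and $C$ denote small and large positive constants, which may change between occurrences. These and all implied constants may depend on $F$, $D$ and any parameter $\eta$ that is present, but never on $v$ or $G$. We always have $0<\delta\le1/2$, so that constant factors can be absorbed into $\delta^{-C}$. Note that if $\deg G\le D$ then
\begin{equation}\label{Hfacts}
H_P(G)\le P^D,\qquad H_P(G+G')\le2H_P(G)H_P(G').
\end{equation}

\section{Weyl differencing}\label{Weyl}

Put $R=2dk+1$. By \eqref{numvars}, we may fix $K$, and then a small $\tau>0$, such that
\begin{equation}\label{Kdef}
2(d-1)R<K<\fh/2^{d-1},\qquad(1-k\tau)K>dR.
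\end{equation}
Put $\kappa=K/(d-1)$, so that $\kappa>2R$. Let $\Gamma$ be the symmetric $d$-linear form with $\Gamma(\bx,\ldots,\bx)=F(\bx)$. By \cite[Lemmas 3.1 and 3.3]{Bir}, or by \cite[Lemma 3]{DL} if $\fh=h(F)$, we have
\begin{equation}\label{multilinear}
\#\{|\bh_1|,\ldots,|\bh_{d-1}|\le H:\Gamma(\bh_1,\ldots,\bh_{d-1},\cdot)=0\}\ll H^{(d-1)n-2^{d-1}K}
\end{equation}
for $H\ge1$, the $\bh_l$ being integer vectors.

Let $\Phi$ be a polynomial of degree at most $d$ in a bounded number of $n$-vectors $\bz_1,\ldots,\bz_s$. We say that $\Phi$ has \emph{type} $\theta$ if its part of degree $d$ is
\[
\sum_{\bi\in\{1,\ldots,s\}^d}\theta_\bi\Gamma(\bz_{i_1},\ldots,\bz_{i_d}),
\]
with $\theta_\bi$ symmetric in $\bi$. Fix a smooth function $W$ of compact support, and put
\[
S=\sum_{\bz_1,\ldots,\bz_s\in\bZ^n}W(\bz_1/P_1,\ldots,\bz_s/P_s)e(\Phi),\qquad V=(P_1\cdots P_s)^n.
\]
It will matter that no factor $P^\eps$ is lost in the next lemma.

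\begin{lemma}\label{WeylLemma}
Let $\Phi$ be real and of type $\theta$, and let $1\le H\le\min P_i$. Then either $S\ll VH^{-K}$, or for each $\bi$ there exists $q\in\bN$ with
\[
q\ll H^{d-1},\qquad\|q\theta_\bi\|\ll H^{d-1}/(P_{i_1}\cdots P_{i_d}).
\]
\end{lemma}

\begin{proof}
Order $\bi$ so that $P_{i_d}$ is the largest of the $P_{i_l}$. Difference with respect to $\bz_{i_1},\ldots,\bz_{i_{d-1}}$ in turn. The resulting phase has degree at most one, and the coefficient vector of $\bz_{i_d}$ is $L(\bh)=d!\,\theta_\bi\Gamma(\bh_1,\ldots,\bh_{d-1},\cdot)$. The weight remains smooth, so Poisson summation in $\bz_{i_d}$ gives
\[
|S/V|^{2^{d-1}}\ll(P_{i_1}\cdots P_{i_{d-1}})^{-n}\sum_{\bh_l\ll P_{i_l}}(1+P_{i_d}\|L(\bh)\|)^{-n-1}.
\]
As $L$ is linear in each $\bh_l$, the box principle bounds the sum by a constant times the number of $\bh$ with $|\bh_l|<P_{i_l}$ for all $l$ and $\|L(\bh)\|<1/P_{i_d}$.

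By \cite[Lemma 12.6]{Dav}, if $L$ is a real symmetric matrix, $AB\le1\le A$ and $0<\lambda\le1$, then
\[
\#\{|\bh|<A:\|L\bh\|<B\}\ll\lambda^{-n}\#\{|\bh|<\lambda A:\|L\bh\|<\lambda B\}.
\]
We apply this to each $\bh_l$ in turn, with $\lambda=H/P_{i_l}$, and find that
\[
|S/V|^{2^{d-1}}\ll H^{-(d-1)n}\#\{|\bh_l|<H:\|L(\bh)\|<H^{d-1}/(P_{i_1}\cdots P_{i_d})\}.
\]
If $\Gamma(\bh_1,\ldots,\bh_{d-1},\cdot)=0$ for every $\bh$ counted here, then \eqref{multilinear} gives $S\ll VH^{-K}$. Otherwise a nonzero coordinate of $d!\,\Gamma(\bh_1,\ldots,\bh_{d-1},\cdot)$ provides $q$.
\end{proof}

Let $W_\infty=W$, and let $W_p$ be the indicator function of $\bZ_p^{ns}$. If $\Phi$ has coefficients in $\bQ_v$ and type $\theta$, then
\begin{equation}\label{decay}
\int W_v(\bz)e_v(\Phi(\bz))\d\bz\ll\max(1,|\theta|_v)^{-\kappa}.
\end{equation}
To see this, apply Lemma \ref{WeylLemma} with $H^{d-1}=c|\theta|_v$ and $P_1=\ldots=P_s\to\infty$. For $v=\infty$ we use the phase $\Phi(\bz/P_1)$, and for $v=p$ we replace the coefficients of $\Phi$ by their fractional parts.

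Next, let $f_1,\ldots,f_m$ be integer polynomials, where $m\le R$, and let $\Phi$ be the sum of $\alpha_1f_1+\ldots+\alpha_mf_m$ and a real linear form. Suppose that $\Phi$ has type $\theta=\theta(\balp)$, and that for each $j$ there is an $\bi$ with $\theta_\bi=\pm\alpha_j$. With this $\bi$, put $B_j=P_{i_1}\cdots P_{i_d}$. Let $\fM(Q)$ be the set of $\balp\in\bT^m$ such that each $\alpha_j$ is within $Q/B_j$ of a rational with denominator at most $Q$.

\begin{lemma}\label{MVE}
If $P^{1-k\tau}\le P_i\le P$ for all $i$, and $1\le Q\le P$, then
\[
\int_{\bT^m}|S|\d\balp\ll\frac V{B_1\cdots B_m},\qquad
\int_{\bT^m\setminus\fM(Q)}|S|\d\balp\ll\frac{Q^{-c}V}{B_1\cdots B_m}.
\]
\end{lemma}

\begin{proof}
Let $1\le H\le P^{1-k\tau}$. By Lemma \ref{WeylLemma}, the set where $|S|>CVH^{-K}$ has measure $O(H^{2(d-1)m}/(B_1\cdots B_m))$, and it lies in $\fM(Q)$ if $H^{d-1}\le cQ$. We sum over dyadic values of $H$, using $K>2(d-1)R$. On the remaining set $S\ll VP^{-dR-c}$, by \eqref{Kdef}.
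\end{proof}

Let $\mu_v$ be the Leray measure on $\{F=0\}\subseteq\bQ_v^n$. On test functions it is given by
\[
\int\phi\d\mu_v=\int_{\bQ_v}\int_{\bQ_v^n}\phi(\bx)e_v(bF(\bx))\d\bx\d b.
\]
By \eqref{decay} we have $\mu_p(\bZ_p^n)=1+O(p^{-2})$, so $\mu=\prod_p\mu_p$ is a finite measure on $\prod_p\bZ_p^n$.

\begin{lemma}\label{sublevel}
We have $n-\sigma>2R$, so $F$ is absolutely irreducible. Fix $E\in\bZ[\bx]$ not divisible by $F$ in $\bQ[\bx]$. For $0<\lambda\le1$ we have
\begin{align}
\label{gradsmall}\mu_v\{|\bx|_v\le1:|\nabla F(\bx)|_v\le\lambda\}&\ll\lambda^6,\\
\label{Esmall}\mu_v\{|\bx|_v\le1:|E(\bx)|_v\le\lambda\}&\ll\lambda^c.
\end{align}
\end{lemma}

\begin{proof}
For \eqref{gradsmall} we may suppose that $\lambda=|a|_v$ with $a\in\bQ_v$. Apply \eqref{decay} to $\by\cdot\nabla F(\bx)/a$, choosing the weight in $\by$ to have nonnegative Fourier transform. This shows that the $\bx\ll1$ with $|\nabla F(\bx)|_v\ll\lambda$ have Haar measure $O(\lambda^\kappa)$. On taking $\lambda=1/p$, and applying the Lang--Weil estimate for suitable large $p$, we get $n-\sigma\ge\kappa>2R$. It also follows that the set in \eqref{gradsmall} is covered by $O(\lambda^{\kappa-n})$ balls of radius $\lambda$. By \eqref{decay}, each ball has $\mu_v$-measure
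\[
\ll\lambda^n\int_{\bQ_v}\max(1,\lambda^d|b|_v)^{-\kappa}\d b\ll\lambda^{n-d}.
\]
Since $\kappa-d>6$, this proves \eqref{gradsmall}.

For \eqref{Esmall}, consider the points at which $|\partial_iF|_v>\lambda'$. The ideal $(E,F)$ contains a nonzero integer polynomial $E_i$ free of $x_i$, and the bounded points with $|E_i|_v\ll\lambda$ have Haar measure $O(\lambda^c)$ in $\bQ_v^{n-1}$. Projection along $x_i$ is at most $d$-to-one, and $\mu_v$ has density $|\partial_iF|_v^{-1}$ in the other coordinates. The measure in question is thus $O(\lambda^c/\lambda'+\lambda'^6)$, and we choose $\lambda'=\lambda^{c/2}$.
\end{proof}

We also need Birch's asymptotic formula, with polynomial dependence on the weights.

\begin{lemma}\label{count}
Let $\phi:\bZ^n\to\bC$ be periodic modulo some $q\le Q$, with $|\phi|\le1$. Let $\psi$ be smooth, with derivatives of orders $0,1,\ldots,n+1$ bounded by $Q$ on $[-2,2]^n$. Then
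\[
P^{d-n}\sum_{\bx\in Z(P)}\phi(\bx)\psi(\bx/P)=\int\phi\d\mu\int_{|\bx|\le1}\psi\d\mu_\infty+O(Q^CP^{-c}).
\]
\end{lemma}

\begin{proof}
First replace the cutoff $|\bx/P|\le1$ by a smooth one, with transition width $\lambda$. By Fourier inversion, the total weight is then a fixed smooth weight times a superposition of linear phases, of total mass $O((Q/\lambda)^C)$. We detect $F=0$ by integrating over $\bT$. By Lemma \ref{MVE} with $m=1$, the complement of $\fM(Q_1)$ contributes $O((Q/\lambda)^CQ_1^{-c})$ to the normalised sum. On $\fM(Q_1)$ we replace the exponential sum by a complete sum times an integral, with total error $O((QQ_1/\lambda)^C/P)$. By \eqref{decay}, completing the singular series and integral costs $O((Q/\lambda)^C/Q_1)$. Taking $Q_1$ to be a small power of $P$ gives the smoothed formula, with error $O((Q/\lambda)^CP^{-c})$.

By homogeneity, the transition region has $\mu_\infty$-measure $O(\lambda)$. The smoothed formula thus shows that it contains $O((\lambda+\lambda^{-C}P^{-c})P^{n-d})$ zeros. Finally, take $1/\lambda$ to be a small power of $P$.
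\end{proof}

\section{Curves through local points}\label{local}

For $\gamma(t)=\gamma_0+\gamma_1t+\ldots+\gamma_mt^m$, where the $\gamma_j$ are $n$-vectors, write
\[
F(\gamma(t))=\sum_{j=0}^{dm}F_j(\gamma)t^j,\qquad F_j(\gamma)=\sum_{i_1+\ldots+i_d=j}\Gamma(\gamma_{i_1},\ldots,\gamma_{i_d}).
\]
We call $\gamma$ a \emph{curve of degree $m$ through $\gamma_0$} if all of the $F_j(\gamma)$ vanish, and a \emph{line} if also $m=1$. We allow $\gamma_m=0$. The curve is \emph{regular} if the Jacobian matrix of $F_1,\ldots,F_{dm}$ with respect to $\gamma_1,\ldots,\gamma_m$ has rank $dm$.

A field $\bK$ of characteristic zero is \emph{admissible} in either of two cases. The first is that $\bK$ is real closed. The second is that $\bK$ has a nontrivial Henselian valuation, and that all quadratic forms in five variables and all cubic forms in ten variables have nontrivial zeros over $\bK$. Each $\bQ_v$ is admissible \cite{Lew}. Admissible fields are large in the sense of Pop \cite{Pop}: if a smooth irreducible $\bK$-variety has a $\bK$-point, then its $\bK$-points are Zariski dense.

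\begin{lemma}\label{lines}
There is a form $E\in\bZ[\bx]$, a multiple in $\bZ[\bx]$ of some $\partial_iF$ and not divisible by $F$, with the following property. If $\bK$ is admissible, $\bx\in\bK^n$ and $F(\bx)=0\ne E(\bx)$, then there is a regular line through $\bx$ over an \'etale $\bK$-algebra of degree $k$.
\end{lemma}

\begin{proof}
Write $F_j(\bx,\by)$ for $F_j(\bx+t\by)$. For $\balp\ne0$, the equations $\sum_{j=1}^d\alpha_j\nabla_\by F_j(\bx,\by)=0$ define a cone in $\bA^{2n}$. At $(\bx,\by)=(a\bz,b\bz)$ they read
\[
\Bigl(\sum_{j=1}^d\alpha_j\binom{d-1}{j-1}a^{d-j}b^{j-1}\Bigr)\nabla F(\bz)=0.
\]
Thus the cone meets some $n$-dimensional subspace in dimension $\sigma$, and so it has dimension at most $n+\sigma$. Let $\Sigma$ be the union of these cones over $\balp\in\bP^{d-1}$. Then $\dim\Sigma\le n+\sigma+d-1$. Hence its fibre $\Sigma_\bx$, which is a cone, has dimension at most $\sigma+d$ for all $\bx$ outside a proper closed subcone of $\{F=0\}$ defined over $\bQ$. Choose an integer form that vanishes on this subcone and is not divisible by $F$, and multiply it by a nonzero $\partial_iF$ to obtain $E$.

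Let $F(\bx)=0\ne E(\bx)$. A general $\bK$-subspace of dimension at most $n-\sigma-d$ meets $\Sigma_\bx$ only at the origin. On a general subspace of dimension $d+1$, the equations $F_1(\bx,\by)=\ldots=F_d(\bx,\by)=0$ therefore describe only regular lines. By the theorems of Bertini and B\'ezout they define a reduced subscheme of $\bP^d$, of dimension zero and degree $d!$. This settles the case $d\ne3$.

Let $d=3$. If $\bK$ is real closed then we use $\bK(\sqrt{-1})$. Otherwise, note that $n-\sigma\ge27$ by Lemma \ref{sublevel}, so we may take a general subspace of dimension $24$. The linear form $F_1$ vanishes on a subspace of this of dimension $23$, and the quadratic form $F_2$ vanishes on a further subspace of dimension $10$. There the cubic form $F_3$ has a nontrivial zero. We obtain a regular line over $\bK$, and so over $\bK\times\bK$.
\end{proof}

We fix $E$ from now on. The next argument is that of Koll\'ar \cite{Kol99}. We repeat it in order to keep track of the degree.

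\begin{lemma}\label{comb}
If $\bK$ is admissible, $\bx\in\bK^n$ and $F(\bx)=0\ne E(\bx)$, then there is a regular curve of degree $k$ through $\bx$ over $\bK$.
\end{lemma}

\begin{proof}
Let $X$ be the smooth locus of the projective hypersurface. We begin by interpreting regularity. The Jacobian matrix of a curve $\gamma$ of degree $m$ represents the map $\bu(t)\mapsto\bu(t)\cdot\nabla F(\gamma(t))$, from vectors of degree at most $m$ vanishing at $t=0$ to polynomials of degree at most $dm$ vanishing at $t=0$. If this is surjective then $\nabla F(\gamma)$ has no zero on $\bP^1$, so $\gamma$ defines a morphism $\bP^1\to X$ of degree $m$. For any such morphism, the exact sequences
\[
0\to\cE\to\cO_X(1)^n\xrightarrow{\nabla F}\cO_X(d)\to0,\qquad0\to\cO_X\to\cE\to T_X\to0
\]
identify the cokernel with $H^1(\bP^1,\gamma^*T_X(-1))$. Regular curves thus correspond to free morphisms.

Let $\bL$ be the algebra from Lemma \ref{lines}. Embed $\operatorname{Spec}\bL$ in $\bP^1_\bK\setminus\{0\}$, and blow up $\bP^1\times\bA^1$ along $\operatorname{Spec}\bL\times\{0\}$. This gives a family of curves over $\bA^1$, with the section $\varsigma=\{0\}\times\bA^1$. Its fibres are $\bP^1$, except that the fibre over $0$ is geometrically a comb with $k$ teeth. Map the handle of the comb to the point $[\bx]$, and map the teeth by the regular line over $\bL$. The result is a $\bK$-morphism $f$ of degree $k$ from the comb to $X$.

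The bundle $f^*T_X(-\varsigma)$ is a sum of copies of $\cO(-1)$ on the handle, and is globally generated on each tooth. Hence its $H^1$ vanishes. By \cite[I.2.17 and II.1.7]{Kol96}, the relative scheme of morphisms to $X$ sending $\varsigma$ to $[\bx]$ is smooth over $\bA^1$ at $f$. As $\bK$ is large, it has a $\bK$-point over $\bA^1\setminus\{0\}$ at which $H^1$ still vanishes. This is a free morphism $\bP^1\to X$ of degree $k$ taking $0$ to $[\bx]$.
\end{proof}

We require a quantitative form of this, uniform in the place. We obtain it by an ultraproduct argument in the style of Ax and Kochen. For $|\bx|_v\le1$, put $\varpi=pE(\bx)$ if $v=p$ and $\varpi=c_0E(\bx)$ if $v=\infty$, where the rational number $c_0>0$ is so small that always $|\varpi|_v\le1/2$.

\begin{lemma}\label{uniform}
Let $\bx\in\bQ_v^n$, with $|\bx|_v\le1$ and $F(\bx)=0\ne E(\bx)$. Then there is a curve of degree $k$ through $\bx$ over $\bQ_v$, with $|\gamma_j|_v\le1/2$ for $j\ge1$, whose Jacobian matrix has a $dk\times dk$ minor $J$ with $|J|_v\ge|\varpi|_v^C$.
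\end{lemma}

\begin{proof}
Suppose not. For each $i\in\bN$ there is then a pair $(v_i,\bx_i)$ for which the assertion fails with $C=i$. We may assume that the $v_i$ are all finite or all infinite. In a nonprincipal ultraproduct of the fields $\bQ_{v_i}$, let $\cO$ consist of the elements $(a_i)$ for which there exists $m\in\bN$ with $|a_i|_{v_i}\le|\varpi_i|_{v_i}^{-m}$ for almost all $i$. This is a valuation ring containing $\bQ$. It contains the coordinates of $\bx=(\bx_i)$, and $E(\bx)$ is a unit. Let $\bK$ be its residue field.

We claim that $\cO$ is Henselian and that $\bK$ is admissible; see \cite[Chapter 4]{EP} for the facts used here. In the infinite case $\cO$ is a convex subring of a real closed field, so it is Henselian and $\bK$ is real closed. In the finite case $\cO$ contains the ultraproduct of the rings $\bZ_{p_i}$, which is a Henselian valuation ring. So $\cO$ is Henselian, as is the induced valuation on $\bK$, and the latter is nontrivial at $\varpi=(\varpi_i)$. The conditions on quadratic and cubic forms pass to $\bK$, on lifting the form to $\cO$ and reducing a primitive zero.

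Lemma \ref{comb} gives a regular curve over $\bK$ through the reduction of $\bx$. By Hensel's lemma it lifts to a curve over $\cO$ through $\bx$, with a minor $J$ that is a unit. Replace $t$ by $\varpi^mt$, with $m$ large and fixed. This ensures that $|\gamma_j|_{v_i}\le1/2$ for $j\ge1$ and almost all $i$, and it multiplies $J$ by a fixed power of $\varpi$. The assertion now holds for almost all $i$ with one value of $C$, which is a contradiction.
\end{proof}

\section{A variance estimate}\label{variance}

Henceforth all curves have degree $k$. Put
\[
T=P^\tau,\qquad P_j=PT^{-j},\qquad B_j=P^dT^{-j},
\]
and
\[
U=\frac{(P_1\cdots P_k)^n}{B_1\cdots B_{dk}},\qquad N=P^{n-d}U.
\]
Let $\cC$ be the set of curves over $\bZ$ with $|\gamma_j|\le2^{k+1}P_j$ for $0\le j\le k$.

\begin{lemma}\label{pairs}
We have $\#\cC\ll N$. For $j=0$ and for $j=k$, there are $O(N^2/P_j^{n-d})$ pairs $\gamma,\gamma'\in\cC$ with $\gamma_j=\gamma_j'$.
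\end{lemma}

\begin{proof}
The phase $\sum_j\alpha_jF_j(\gamma)$ has type $\theta_\bi=\alpha_{i_1+\ldots+i_d}$, and $P_{i_1}\cdots P_{i_d}=B_{i_1+\ldots+i_d}$. The first claim therefore follows from Lemma \ref{MVE}. Two curves with $\gamma_j=\gamma_j'$ share the equation $F(\gamma_j)=0$, so they satisfy $R$ equations in all, and Lemma \ref{MVE} applies in the same way.
\end{proof}

Fix a smooth function $\omega\ge0$ on $\bR^n$ that is positive precisely on $(-1,1)^n$. For $\bx\in Z$, define
\[
r(\bx)=\sum_{\gamma_0=\bx}\Omega(\gamma),\qquad\Omega(\gamma)=\prod_{j=1}^k\omega(\gamma_j/P_j),
\]
where the sum is over curves with integer coefficients. By Lemma \ref{pairs},
\begin{equation}\label{rmoments}
\sum_{\bx\in Z(P)}r(\bx)\ll N,\qquad\sum_{\bx\in Z(P)}r(\bx)^2\ll P^{n-d}U^2.
\end{equation}

We now study the local densities attached to $r(\bx)$. Take $W_\infty=\prod_{j=1}^k\omega(\gamma_j)$. For $|\bx|_v\le1$ and $\bbet\in\bQ_v^{dk}$, put $\gamma_0=\bx$ and
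\[
I_v(\bbet;\bx)=\int W_v\,e_v\Bigl(\sum_{j=1}^{dk}\beta_jF_j(\gamma)\Bigr)\d\gamma_1\cdots\d\gamma_k.
\]

\begin{lemma}\label{Ibound}
If $0<\lambda\le1$ and $|\nabla F(\bx)|_v\ge\lambda$, then
\[
I_v(\bbet;\bx)\ll\lambda^{-C}\max(1,|\bbet|_v)^{-\kappa}.
\]
\end{lemma}

\begin{proof}
As a polynomial in $\gamma_1,\ldots,\gamma_k$, the phase has a type whose entries are $\beta_d,\ldots,\beta_{dk}$. So \eqref{decay} suffices if
\begin{equation}\label{top}
\max(1,|\beta_d|_v,\ldots,|\beta_{dk}|_v)\ge(c\lambda)^d|\bbet|_v.
\end{equation}
Suppose that \eqref{top} fails. Start at an index $j$ with $|\beta_j|_v=|\bbet|_v$, and repeatedly move to any later index $i$ with $|\beta_i|_v>c\lambda|\beta_j|_v$. We arrive at some $j<d$ for which
\[
|\beta_j|_v\ge(c\lambda)^{d-1}|\bbet|_v>1/(c\lambda),\qquad|\beta_i|_v\le c\lambda|\beta_j|_v\quad(i>j).
\]
Note that $j\le k$. The forms $F_i$ with $i<j$ are free of $\gamma_j$, and $F_j$ is the sum of $\nabla F(\bx)\cdot\gamma_j$ and terms free of $\gamma_j$.

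If $v=\infty$ then the derivative of the phase in a suitable coordinate of $\gamma_j$ has size $\gg\lambda|\beta_j|$, while its higher derivatives are $O(\lambda|\beta_j|)$. Repeated integration by parts gives the result. If $v=p$, let $q=\max(1,\max_{i>j}|\beta_i|_p)$, which is a power of $p$. Translating $\gamma_j$ by $q\bu$, with $\bu\in\bZ_p^n$, multiplies the integral by $e_p(q\beta_j\bu\cdot\nabla F(\bx))$. Since $|q\beta_j\nabla F(\bx)|_p>1$, the integral vanishes.
\end{proof}

For $\nabla F(\bx)\ne0$, define
\[
\rho_v(\bx)=\int_{\bQ_v^{dk}}I_v(\bbet;\bx)\d\bbet.
\]
As $\kappa>dk+3$, the range $|\bbet|_v\ge Q\ge1$ contributes $O(\lambda^{-C}Q^{-3})$. For $v=p$, the contribution of $|\bbet|_p\le p^l$ depends only on $\bx$ modulo $p^l$, and it equals $1$ if $l=0$. For $v=\infty$ we have $\nabla_\bx I_\infty\ll|\bbet|$. Thus, if $|\nabla F|_v\ge\lambda$ at both $\bx$ and $\bx'$, then
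\begin{equation}\label{continuity}
\begin{aligned}
\rho_p(\bx)-1&\ll\lambda^{-C}p^{-3},\\
\rho_p(\bx)-\rho_p(\bx')&\ll\lambda^{-C}p^{-3l}\qquad(\bx\equiv\bx'\bmod p^{l-1}),\\
\rho_\infty(\bx)-\rho_\infty(\bx')&\ll\lambda^{-C}|\bx-\bx'|^c.
\end{aligned}
\end{equation}
By Fourier inversion, the image of the measure $W_v\d\gamma$ under $(F_1,\ldots,F_{dk})$ has a continuous density, whose value at the origin is $\rho_v(\bx)$. Let $F(\bx)=0\ne E(\bx)$. We apply Hensel's lemma, or the inverse function theorem, on a ball of radius $|\varpi|_v^C$ about the curve from Lemma \ref{uniform}. This yields
\begin{equation}\label{lower}
\rho_p(\bx)\ge(|E(\bx)|_p/p)^C,\qquad\rho_\infty(\bx)\gg|E(\bx)|^C.
\end{equation}

Fix $p_0$ so large that $\rho_p(\bx)\ge1/2$ whenever $p>p_0$ and $p\nmid\nabla F(\bx)$. Let $Q=P^{c_1}$, where $c_1>0$ is a sufficiently small constant. For $\bx\in Z$, put
\[
w_p(\bx)=\begin{cases}1,&\text{if }p>p_0\text{ and }p\nmid\nabla F(\bx)\\ p/|E(\bx)|_p,&\text{otherwise,}\end{cases}
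\]
and
\[
w(\bx)=\prod_{p\le Q}w_p(\bx),\qquad\fS(\bx)=\prod_{p\le Q}\rho_p(\bx).
\]
Let $\nu(\bx)$ be the product of the primes $p\le Q$ that divide $\nabla F(\bx)$. We say that $\bx\in Z(P)$ is \emph{$M$-good} if $w(\bx)\le M$ and $|E(\bx/P)|\ge1/M$. Since some $\partial_iF$ divides $E$, such a point has $|\nabla F(\bx)|_p\ge1/w_p(\bx)$ and $|\nabla F(\bx/P)|\gg1/M$. By \eqref{continuity} and \eqref{lower}, if $M\ge2$ then it also has
\begin{equation}\label{goodlower}
\fS(\bx)\ge M^{-C},\qquad\rho_\infty(\bx/P)\ge M^{-C}.
\end{equation}

\begin{lemma}\label{bad}
Let $1\le M\le Q$. All but $O(M^{-c}P^{n-d})$ points of $Z(P)$ are $M$-good, and all but $O(M^{-4}P^{n-d})$ have $\nu(\bx)\le M$.
\end{lemma}

\begin{proof}
The points with $|E(\bx/P)|<1/M$ are dealt with by \eqref{Esmall} and Lemma \ref{count}, applied to a smooth majorant. If $M<w(\bx)<\infty$ then $w(\bx)$ has a divisor $q\in(M,MQ]$. The condition $q\mid w(\bx)$ depends only on $\bx$ modulo $q$. By Lemma \ref{sublevel}, the condition $p^l\mid w_p(\bx)$ has $\mu_p$-measure
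\[
\ll\min(p^{-6},p^{-c(l-1)})\le p^{-3-c(l-1)/2}.
\]
An Euler product now shows that $\sum_qq^{c'}\mu\{q\mid w\}\ll1$ for some $c'>0$. We sum the estimate of Lemma \ref{count} over $M<q\le MQ$. The main terms give $O(M^{-c'})$, and the errors give $O(Q^CP^{-c})$, which is $O(Q^{-4})$ for small $c_1$. The argument for $\nu$ is the same, using $\mu\{q\mid\nu\}\ll q^{-5}$.
\end{proof}

\begin{lemma}\label{var}
For $M\ge2$ we have
\[
\sum_{\bx\ M\text{-good}}\bigl|r(\bx)/U-\fS(\bx)\rho_\infty(\bx/P)\bigr|^2\ll M^CP^{n-d-c}.
\]
\end{lemma}

\begin{proof}
By orthogonality, $r(\bx)$ is the integral over $\bT^{dk}$ of
\[
S_\bx(\balp)=\sum_{\gamma_1,\ldots,\gamma_k\in\bZ^n}\Omega(\gamma)e\Bigl(\sum_{j=1}^{dk}\alpha_jF_j(\gamma)\Bigr)\qquad(\gamma_0=\bx).
\]
Let $r_0(\bx)$ be the contribution of $\fM(Q)$. Then $\sum_{\bx\in Z}\omega(\bx/2P)|r(\bx)-r_0(\bx)|^2$ is the integral of
\[
\sum_{\bx\in\bZ^n}\omega(\bx/2P)e(\alpha_0F(\bx))S_\bx(\balp)\overline{S_\bx(\balp')}
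\]
over $\alpha_0\in\bT$ and $\balp,\balp'\notin\fM(Q)$. This is the exponential sum for two curves through a common point, and the range lies outside its major arcs. Lemma \ref{MVE} gives
\begin{equation}\label{minor}
\sum_{\bx\in Z(P)}|r(\bx)-r_0(\bx)|^2\ll Q^{-c}P^{n-d}U^2.
\end{equation}

The boxes comprising $\fM(Q)$ are disjoint. On one of them write $\alpha_j=b_j+\beta_j/B_j$, where $b_j$ has denominator at most $Q$ and $|\beta_j|\le Q$. Splitting into residue classes and comparing sums with integrals, we obtain
\[
r_0(\bx)/U=\Bigl(\sum_\bb\prod_{p\le Q}I_p(\bb;\bx)\Bigr)\int_{|\bbet|\le Q}I_\infty(\bbet;\bx/P)\d\bbet+O(Q^C/P_k).
\]
Let $\bx$ be $M$-good. There are at most $q^{dk}$ vectors $\bb$ modulo one with least common denominator $q$, and for these the product is $O(M^Cq^{1-\kappa})$ by Lemma \ref{Ibound}. With error $O(M^C/Q)$ we may therefore complete the integral, and extend the sum to all $\bb$ whose denominator has no prime factor exceeding $Q$. The main term becomes $\fS(\bx)\rho_\infty(\bx/P)$, and the lemma follows from \eqref{minor}.
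\end{proof}

\section{A transference principle}\label{transference}

We can now pass from the hypersurface to the curves. The following statement makes no reference to polynomial phases.

\begin{prop}\label{transfer}
Let $P^{-c}\le\delta\le1/2$. Let $f:Z\to\bC$ satisfy $|f|\le1$ and
\[
\Bigl|\sum_{\bx\in Z(P)}f(\bx)\Bigr|\ge\delta P^{n-d}.
\]
Then for at least $\delta^CN$ curves $\gamma\in\cC$ there is an arithmetic progression $I\subseteq[1,T]\cap\bZ$ such that $|\sum_{s\in I}f(\gamma(s))|\ge\delta^CT$.
\end{prop}

\begin{proof}
We first insert the weight $r(\bx)$. Let $M=\delta^{-C}$, and partition $[-1,1]^n$ into cubes of side about $M^{-C_1}$, where $C_1$ is a large constant. Retain the cubes on which $|E|\ge1/M$ throughout. On the others $|E|<2/M$. By Lemma \ref{bad} and the box principle, there exists $w_0\le M$ such that
\[
\Bigl|\sum_{\bx\in\cX}f(\bx)\Bigr|\ge M^{-2}P^{n-d},
\]
where $\cX$ is the set of $\bx\in Z(P)$ with $w(\bx)=w_0$ and $\bx/P$ in a retained cube. Lemma \ref{var}, \eqref{goodlower} and Cauchy's inequality now give
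\begin{equation}\label{weighted}
\Bigl|\sum_{\bx\in\cX}\frac{f(\bx)r(\bx)}{\fS(\bx)\rho_\infty(\bx/P)}\Bigr|\gg M^{-2}N.
\end{equation}

Next we remove the denominator. Let $p\le Q$, and note that $w_p$ is constant on $\cX$. For $l\ge1$, choose a representative in $\cX$ of each class modulo $p^l$ that meets $\cX$, and let $u_l(\bx)$ be the value of $1/\rho_p$ at the representative of the class of $\bx$. Put $u_0=1$. By \eqref{continuity} and \eqref{lower},
\[
\frac1{\rho_p(\bx)}=1+\sum_{l\ge1}(u_l(\bx)-u_{l-1}(\bx)),\qquad u_l-u_{l-1}\ll w_p^Cp^{-3l}.
\]
On multiplying over $p\le Q$, we find that $1/\fS(\bx)=\sum_qa_q(\bx)$ for $\bx\in\cX$, where $a_q$ has period $q$ and $a_q\ll M^Cq^{-2}$. In view of \eqref{rmoments}, the bound \eqref{weighted} survives if we truncate this series at a suitable power of $M$. By \eqref{continuity}, it also survives if we replace $1/\rho_\infty$ by a constant on each cube, provided that $C_1$ is large enough. We may then restrict to one value of $q$, one class modulo $qw_0$ and one cube, losing only a power of $M$.

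On such a class, the condition $w(\bx)=w_0$ says that $\nu'(\bx)=1$, where $\nu'=\nu/\gcd(\nu,w_0)$. Replace the indicator function of this condition by the sum of the M\"obius function over the divisors $m\le M_1$ of $\nu'(\bx)$. The two agree unless $\nu(\bx)>M_1$, and they never differ by more than $M_1$. By Lemma \ref{bad}, \eqref{rmoments} and Cauchy's inequality, the error is $O(N/M_1)$. This is acceptable if $M_1$ is a large enough power of $M$, and $M_1\le Q$ since $\delta\ge P^{-c}$. We restrict to one value of $m$ and one class modulo $m$. The outcome is that
\begin{equation}\label{Ysum}
\Bigl|\sum_{\bx\in Z\cap\cY}f(\bx)r(\bx)\Bigr|\ge\delta^CN,
\end{equation}
where $\cY$ is the intersection of a cube in $[-P,P]^n$ with a residue class to some modulus $q_0\le\delta^{-C}$.

Finally we slide along the curves. For each $s\in\bZ$, the substitution $t\mapsto t+s$ permutes the curves over $\bZ$. The sum in \eqref{Ysum} is therefore
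\[
\frac1{\lfloor T\rfloor}\sum_\gamma\sum_{1\le s\le T}1_\cY(\gamma(s))f(\gamma(s))\Omega(\gamma(\cdot+s)).
\]
Only curves in $\cC$ contribute. As $\#\cC\ll N$, the inner sum has modulus at least $\delta^CT$ for at least $\delta^CN$ of them. For each of these, the function $s\mapsto\Omega(\gamma(\cdot+s))$ has bounded variation on $[1,T]$, and the set $\{s:\gamma(s)\in\cY\}$ is a disjoint union of $O(q_0)$ progressions. Partial summation completes the proof.
\end{proof}

\section{Rational approximations}\label{descent}

We shall use two standard forms of Weyl's inequality in one variable; see \cite[Proposition 4.3 and Lemma 4.5]{GT} and \cite[\S1.1]{Tao}. Let $a(t)=\sum a_it^i$ be a real polynomial of bounded degree.
\begin{enumerate}[(W1)]
\item If $|\sum_{s\in I}e(a(s))|\ge\delta T$ for a progression $I\subseteq[1,T]$, then there exists $q\le\delta^{-C}$ with $\|qa_i\|\le\delta^{-C}T^{-i}$ for all $i\ge1$.
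\item Let $T\ge\delta^{-C}$ and $0<\eps\le\delta^C$. If $\|a(s)\|\le\eps$ for at least $\delta T$ integers $s\in[1,T]$, then there exists $q\le\delta^{-C}$ with $\|qa_i\|\le\eps\delta^{-C}T^{-i}$ for all $i\ge1$.
\end{enumerate}
Observe also that the leading coefficient $\gamma_k$ of a curve is a zero of $F$. By Lemma \ref{pairs} and Cauchy's inequality,
\begin{equation}\label{leading}
\cC'\subseteq\cC,\quad\#\cC'\ge\delta N\quad\Longrightarrow\quad\#\{\gamma_k:\gamma\in\cC'\}\gg\delta^2P_k^{n-d}.
\end{equation}

\begin{lemma}\label{concentration}
Let $\eta>0$. Let $G=\sum g_I\bx^I$ be a reduced form of degree $j$, where $1\le j\le D$. Let $Y\ge\delta^{-C}$ and $0<\eps\le\delta^C$, and suppose that $\|G(\by)\|\le\eps$ for at least $\delta Y^{n-d}$ points $\by\in Z(Y)$. Then there exists $q\le Y^\eta\delta^{-C}$ with
\[
\|qg_I\|\le\eps Y^{\eta-j}\delta^{-C}\quad\text{for all }I.
\]
\end{lemma}

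\begin{proof}
Apply Proposition \ref{transfer}, with $P=Y$, to the indicator function of the given points. The coefficient of $t^{jk}$ in $G(\gamma(t))$ is $G(\gamma_k)$. By (W2) and the box principle, there exists $q\le\delta^{-C}$ such that $\|qG(\gamma_k)\|\le\eps\delta^{-C}T^{-jk}$ for at least $\delta^CN$ curves. Put $Y_1=2^{k+1}Y^{1-k\tau}$. By \eqref{leading}, we have
\[
\|qG(\by)\|\le\eps\delta^{-C}(Y_1/Y)^j
\]
for at least $\delta^CY_1^{n-d}$ points $\by\in Z(Y_1)$. This has the same form as our hypothesis, so we may repeat the step any fixed number $s$ of times. We obtain $Y_s\asymp Y^{(1-k\tau)^s}$, an integer $q\le\delta^{-C}$ and a set $\cA\subseteq Z(Y_s)$ such that
\begin{equation}\label{smallscale}
\#\cA\ge\delta^CY_s^{n-d},\qquad\|qG(\by)\|\le\eps\delta^{-C}(Y_s/Y)^j\quad(\by\in\cA).
\end{equation}
Here $C$ depends on $s$.

We claim that no nonzero reduced form of degree $j$ vanishes on $\cA$. If one did, we could take it to have coprime integer coefficients. Choose a prime $p\asymp Y_s^c$. Since $p$ is large, $F$ is absolutely irreducible modulo $p$ and keeps its leading monomial, so it does not divide our form modulo $p$. The two forms thus have $O(p^{n-2})$ common zeros modulo $p$. Each class that is nonsingular for $F$ has $\mu_p$-measure $p^{1-n}$, and the singular classes have total measure $O(p^{-6})$. Lemma \ref{count} gives $\#\cA\ll Y_s^{n-d}/p$. This contradicts \eqref{smallscale}, since $Y$ exceeds a sufficiently large power of $1/\delta$.

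Let $m$ be the number of reduced monomials of degree $j$. By the claim, there are $\by_1,\ldots,\by_m\in\cA$ for which the matrix $(\by_i^I)$ is nonsingular. Let $q'\ll Y_s^{jm}$ be the modulus of its determinant. Cramer's rule and \eqref{smallscale} give
\[
\|qq'g_I\|\ll\eps\delta^{-C}Y_s^{j(m+1)}Y^{-j}.
\]
It remains to choose $s$ so that $j(m+1)(1-k\tau)^s\le\eta$.
\end{proof}

We say that $G$ is \emph{$\delta$-major} on a curve $\gamma$ if there exists $q\le1/\delta$ such that the coefficients $a_i$ of $G(\gamma(t))$ satisfy $\|qa_i\|\le\delta^{-1}T^{-i}$ for all $i\ge1$.

\begin{lemma}\label{structure}
Let $\eta>0$ and $\deg G\le D$. If $G$ is $\delta$-major on at least $\delta N$ curves in $\cC$, then $H_P(G)\le P^\eta\delta^{-C}$.
\end{lemma}

\begin{proof}
We may assume that $G=\sum g_I\bx^I$ is reduced and, by \eqref{Hfacts}, that $\delta\ge P^{-c}$. We induct on the degree $j$, the case $j=0$ being trivial. Let $G_j$ be the part of $G$ of degree $j$. A single $q\le1/\delta$ serves for at least $\delta^2N$ curves, and for these $\|qG_j(\gamma_k)\|\le\delta^{-1}T^{-jk}$. By \eqref{leading} we may apply Lemma \ref{concentration} to $qG_j$, with $Y=2^{k+1}P_k$ and an exponent $\eta'$ to be chosen. With $M=P^{\eta'}\delta^{-C}$, we obtain $q'\le M$ such that
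\[
\|q'g_I\|\le MP^{-j}\qquad(|I|=j).
\]
Thus $H_P(G_j)\le M$. Moreover, for every $\gamma\in\cC$, the coefficient of $t^i$ in $q'G_j(\gamma(t))$ is within $O(MT^{-i})$ of an integer. Hence $G-G_j$ satisfies our hypothesis with $c\delta/M$ in place of $\delta$. The inductive hypothesis gives
\[
H_P(G-G_j)\ll P^{\eta/2}(M/\delta)^{C'},
\]
where $C'$ does not depend on $\eta'$. We take $\eta'=\eta/(2C'+2)$ and use \eqref{Hfacts}.
\end{proof}

\section{Equidistribution}\label{pruning}

In this section we prove Theorem \ref{thm2}, and deduce Theorem \ref{thm1}. Write
\[
S_P(G)=P^{d-n}\sum_{\bx\in Z(P)}e(G(\bx)).
\]
If $|S_P(G)|\ge\delta\ge P^{-c}$, then Proposition \ref{transfer} and (W1) show that $G$ is $\delta^C$-major on at least $\delta^CN$ curves. Lemma \ref{structure} then gives $H_P(G)\le P^{\eta/2}\delta^{-C}$. Consequently, for each $\eta>0$ there exists $c(\eta)>0$ such that
\begin{equation}\label{weak}
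H_P(G)\ge P^\eta\quad\Longrightarrow\quad S_P(G)\ll P^{-c(\eta)}.
\end{equation}
To handle smaller values of $H_P(G)$ we change the scale. This is the device by which complete sums and oscillatory integrals are bounded in \cite{Bir,Chow}.

Let $H=H_P(G)$. We may assume that $H$ is large, and that $G$ is reduced and has no constant term. Then
\[
G(\bx)=a(\bx)/q+\beta(\bx/P),
\]
where $q\le H$, the polynomial $a$ has integer coefficients $a_I$, and $\beta$ has coefficients $|\beta_I|\le H/q$. For $Y\ge1$, put $G_Y(\bx)=a(\bx)/q+\beta(\bx/Y)$. When Lemma \ref{count} is applied to $S_Y(G_Y)$, the main term does not depend on $Y$. So there is a constant $A\ge3$ such that, with $Y=H^A$,
\begin{equation}\label{rescale}
S_P(G)=S_Y(G_Y)+O(1/H)\qquad\text{if }P\ge Y.
\end{equation}
If $P<Y$ then \eqref{weak}, with $\eta=1/A$, and \eqref{Hfacts} already give $S_P(G)\ll H^{-c}$.

Suppose that $P\ge Y$. We claim that $H_Y(G_Y)\ge H$. Otherwise there exists $q'<H$ with
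\[
\|q'a_I/q+q'\beta_IY^{-|I|}\|<HY^{-|I|}\quad\text{for all }I.
\]
Then $\|q'a_I/q\|<H/Y+H^2/(qY)<1/q$, so $q'a_I/q$ is an integer. It follows that $|q'\beta_I|<H$ for all $I$, whence $H_P(G)<H$, which is absurd. Now \eqref{weak} at scale $Y$ gives $S_Y(G_Y)\ll H^{-c}$. Together with \eqref{rescale}, this proves Theorem \ref{thm2}.

For Theorem \ref{thm1}, we rescale $F$ to have integer coefficients. It has a nonsingular zero in each $\bQ_p$, as explained in \cite[\S7]{Chow}, and a nonsingular real zero because it is irreducible of odd degree. Hence $\#Z(P)\gg P^{n-3}$, by Lemma \ref{count}. Let $G$ be a nontrivial integer combination of $G_1,\ldots,G_r$. If $H_P(G)$ does not tend to infinity, then a single $q$ occurs in its definition for arbitrarily large $P$, with $\|qg_I\|\ll1/P$ for all $I\ne0$. These $g_I$ are then rational, so $G$ lies in \eqref{obstruction}. Thus, if no such $G$ lies in \eqref{obstruction}, then Theorem \ref{thm2} and Weyl's criterion give equidistribution. Conversely, a polynomial in \eqref{obstruction} takes only finitely many values modulo one on $Z$. This completes the proof of Theorem \ref{thm1}.

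\section{Nilmanifolds}\label{nil}

We begin by feeding Theorem \ref{thm2} back into \S\ref{descent}. The argument follows the proof of \cite[Lemma 4.5]{GT}.

\begin{lemma}\label{sharp}
Lemmas \ref{concentration} and \ref{structure} hold with $\eta=0$.
\end{lemma}

\begin{proof}
Assume the hypotheses of Lemma \ref{concentration}. Let $m=\lceil C/\delta\rceil$ and $L=1/(4m\eps)$. For each positive integer $l\le L$ we have $\|lG(\by)\|\le1/(4m)$ for at least $\delta Y^{n-d}$ points of $Z(Y)$. At these values the Fej\'er kernel of order $m$ is $\gg m$. As it is nonnegative and $\#Z(Y)\ll Y^{n-d}$, its Fourier expansion gives $u\in[1,m]$ with $|S_Y(ulG)|\gg\delta$. By Theorem \ref{thm2}, we have $H_Y(ulG)\le\delta^{-C}$. The box principle now provides $q\le\delta^{-C}$ such that
\[
\|qlg_I\|\le\delta^{-C}Y^{-j}\quad\text{for all }I,
\]
for at least $\delta^CL$ values of $l\le L$. We apply (W2) to each linear polynomial $l\mapsto qg_Il$, and multiply the resulting denominators. This gives $q'\le\delta^{-C}$ with $\|q'g_I\|\le\delta^{-C}Y^{-j}/L$ for all $I$, which is Lemma \ref{concentration} with $\eta=0$. The proof of Lemma \ref{structure} now applies with $\eta=\eta'=0$.
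\end{proof}

To prove Theorem \ref{thm3}, suppose that its left hand side has modulus at least $\delta P^{n-d}$. We must find $\chi\ne0$ with $|\chi|+H_P(\chi\circ g)\le\delta^{-C}$. Each $\chi\circ g$ is a real polynomial of degree at most $D$, so by \eqref{Hfacts} we may assume that $\delta\ge P^{-c}$. By Proposition \ref{transfer}, for at least $\delta^CN$ curves $\gamma\in\cC$ the sequence $g(\gamma(s))\Lambda$ fails to be $\delta^C$-equidistributed along a progression $I\subseteq[1,T]$ of length at least $\delta^CT$.

By its Taylor expansion \cite[Lemma 6.7]{GT}, the map $g$ is a product of terms $a^{b(\bx)}$, where $a\in\cG_i$ and $b$ is an integer-valued polynomial of degree at most $i$. Hence $g\circ\gamma$ is a polynomial sequence adapted to the filtration $(\cG_{\lceil i/k\rceil})_i$, which has degree $kD$ and the same Mal'cev basis. We apply \cite[Theorem 2.9]{GT} along $I$. It provides a horizontal character with $0<|\chi|\le\delta^{-C}$ for which $\chi\circ g\circ\gamma$ has smoothness norm at most $\delta^{-C}$ on $I$. In particular this polynomial changes, modulo one, by at most $\delta^{-C}/T$ between consecutive elements of $I$. Its exponential sum over a suitable subprogression therefore has modulus at least $\delta^CT$. By (W1), the polynomial $\chi\circ g$ is $\delta^C$-major on $\gamma$.

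There are at most $\delta^{-C}$ possibilities for $\chi$, so one of them serves for at least $\delta^CN$ curves. Lemma \ref{sharp} gives $H_P(\chi\circ g)\le\delta^{-C}$, and Theorem \ref{thm3} is proved.

We do not expect \eqref{numvars} to be sharp. The factor $d!$ enters only through Lemma \ref{lines}, and is the price of avoiding local obstructions to the existence of curves. For cubic forms, the number $208$ reflects the thirteen equations satisfied by two conics through a point. It would be interesting to know whether Theorem \ref{thm1} holds under Chow's original hypothesis $h>16$.

\end{document}
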